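\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Nonorthogonal Finite Symmetry Groups of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d \geq 18$ we construct a finite group which acts smoothly and faithfully on the sphere $S^d$ but is not isomorphic to a subgroup of $\Or(d+1)$. For primes $p \geq 29$ with $p \equiv 5 \bmod 8$, the least dimension of a sphere with a faithful smooth action of $\SL_2(p)$ turns out to be $(p+7)/2$, whereas a linear action requires dimension $p-2$. The actions come from an equivariant vector bundle of rank three whose symmetries do not lift to its spin structure. From external tensor products we obtain groups acting on $S^d$ with no faithful representation of degree polynomial in $d$.
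\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A finite subgroup of the orthogonal group $\Or(d+1)$ acts smoothly and faithfully on the unit sphere $S^d$. In high dimensions many smooth actions are not conjugate to these linear ones. One may still ask whether they involve any new \emph{groups}: is every finite group of diffeomorphisms of $S^d$ isomorphic to a subgroup of $\Or(d+1)$?

The answer is yes for $d \leq 3$ (see \cite{DL} for $d=3$), and for orientation-preserving actions when $d=4$ \cite{CKS}. Counterexamples are known among topological actions: see \cite{CKS} for $d=4$, and \cite{Z3}, where Zimmermann gives actions in every dimension $d>5$ which are not locally linear. The smooth case is left open there. We refer to \cite{Z2} for a survey, and to \cite{GMZ} for the parallel question about Euclidean spaces.

In this paper we answer the smooth question in the negative.

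\begin{theorem} \label{main}
For every $d \geq 18$ there is a finite group which acts smoothly and faithfully on $S^d$, on the disk $D^{d+1}$, and on $\R^{d+1}$, and which is not isomorphic to a subgroup of $\Or(d+1)$.
\end{theorem}

For $d=18$ the group is $\SL_2(29)$. It belongs to a family for which we can find the minimal dimension exactly. When $p \equiv 1 \bmod 4$ is prime, the smallest sphere with a faithful linear action of $\SL_2(p)$ has dimension $p-2$. For smooth actions on homology spheres the known lower bound is $(p-1)/2$, and the true minimum is listed as open in \cite{Z2}. (See Proposition 1 there and the discussion after it.)

\begin{theorem} \label{sharp}
Let $p \geq 29$ be a prime with $p \equiv 5 \bmod 8$. The following are equivalent:
\begin{enumerate}
\item $d \geq (p+7)/2$.
\item $\SL_2(p)$ acts smoothly and faithfully on $D^{d+1}$.
\item $\SL_2(p)$ acts smoothly and faithfully on $S^d$.
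\item $\SL_2(p)$ acts smoothly and faithfully on an integral homology $d$-sphere.
\end{enumerate}
\end{theorem}

Next, one might hope to replace $d+1$ by a modest function of $d$. Some function will do: by Mundet i Riera \cite{Mun}, a finite group of diffeomorphisms of $S^d$ has an abelian subgroup of bounded index, and Smith theory bounds the rank of this subgroup. However no polynomial suffices.

\begin{theorem} \label{superpoly}
As $d \to \infty$, there are finite groups acting smoothly and faithfully on $S^d$, all of whose faithful complex representations have degree at least
\[
d^{(1-o(1))\log_2 d}.
\]
\end{theorem}

One step uses a lifting test found in the paper \cite{GS} of Ganguly and Spallone. They decide whether a real representation of a symmetric group lifts to the Pin group by inspecting involutions only, through the multiplicity of the eigenvalue $-1$. Such a test needs no representation of the whole group. It applies equally to an equivariant vector bundle, whose fibres are representations of the point stabilizers, and a bundle can be much smaller than any nontrivial representation. We build a bundle of rank $3$ for $\PSL_2(p)$ which fails the test. The double cover $\SL_2(p)$ then acts faithfully on the associated spinors, at a cost of four dimensions regardless of $p$.

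The base of the bundle is a disk on which $\PSL_2(p)$ has no fixed point. Actions of this kind go back to Floyd and Richardson \cite{FR} and Oliver \cite{Oli}. Ours is made from an acyclic $2$-complex of Oliver and Segev \cite{OS}. Equivariant thickening of complexes, and the use of equivariant bundles to build actions, are established techniques; see \cite{EL} and \cite{Paw}. We carry out the thickening by hand because its exact dimension matters.

The paper is arranged as follows. Section \ref{prelim} fixes notation and adapts the lifting test to bundles. In Section \ref{disk} we construct the disk, by means of a computation with character values. Section \ref{bundle} constructs the bundle and gives numerical data. The lower bound in Theorem \ref{sharp} is proved in Section \ref{lower}. In Section \ref{products} we form direct and central products, and deduce Theorems \ref{main} and \ref{superpoly}.

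\section{Notation and Preliminaries} \label{prelim}

\subsection{Actions}
Manifolds, bundles and actions on them are smooth, and corners are rounded equivariantly. If a finite group acts faithfully on a connected manifold, then each point stabilizer acts faithfully on the tangent space. In particular a faithful action on $D^{d+1}$ restricts to faithful actions on the boundary $S^d$ and on the interior $\R^{d+1}$.

We use two facts from Smith theory \cite[Chapter III]{Bre}. Let $P$ be a finite $\ell$-group, with $\ell$ prime. If $P$ acts on a finite acyclic complex, its fixed set is connected. If $P$ acts on a mod $\ell$ homology $d$-sphere, its fixed set is a mod $\ell$ homology $r$-sphere, and $d-r$ is even when $\ell$ is odd. Here $r=-1$ stands for the empty set.

\subsection{The Groups} \label{groups}
Throughout, $p \geq 29$ is a prime with $p \equiv 5 \bmod 8$. Put
\[
n=\frac{p+1}{2},
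\]
so that $n \geq 15$ and $n \equiv 3 \bmod 4$. Write $G=\SL_2(p)$, write $z$ for its central involution, and put $Q=G/\langle z \rangle=\PSL_2(p)$. The group $Q$ is simple, and $G$ is its only nonsplit central extension by a group of order $2$ \cite[V.25.7]{Hup}. The Sylow $2$-subgroups of $G$ are quaternion of order $8$. We write $C_m$ and $D_m$ for the cyclic and dihedral groups of order $m$.

Let $B=U \rtimes T$ be the image in $Q$ of the upper triangular matrices, with $U \cong C_p$ unipotent and $T \cong C_{n-1}$ diagonal. Each element of $Q$ is conjugate into $U$, into $T$, or into a nonsplit torus $C_n$.

The character table of $G$ may be found in \cite[Section 5.2]{FH}. The nontrivial irreducible characters have degrees $(p \pm 1)/2$, $p-1$, $p$ and $p+1$. Fix one of degree $n$ and call it $\chi$. It factors through $Q$, and its values on nonidentity elements of $Q$ are:
\begin{enumerate}
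\item $(1 \pm \sqrt p)/2$ on $U$, the two signs occurring equally often;
\item $\alpha(t)$ for $t \in T$, where $\alpha$ is the character of $T$ of order $2$;
\item $0$ on the nonsplit torus.
\end{enumerate}
Since $|T|$ is twice an odd number, $\chi$ takes the value $-1$ on involutions. Being real-valued of odd degree, $\chi$ is the character of a real orthogonal representation $V$ of $Q$. It preserves orientation because $Q$ is perfect.

\begin{lemma} \label{linear}
Let $W \neq 0$ be a representation of $G$ on which $z$ acts by $-1$. If $W$ is complex, then $\dim_\C W \geq (p-1)/2$. If $W$ is real, then $\dim_\R W \geq p-1$.
\end{lemma}

\begin{proof}
No constituent of $W$ is trivial, which gives the first claim. Suppose $W$ is real of dimension less than $p-1$. Then $W \otimes \C$ is irreducible, of degree $n-1$ or $n$. But a Sylow $2$-subgroup of $G$ makes $W$ a vector space over the quaternions, and neither $n-1$ nor $n$ is a multiple of $4$.
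\end{proof}

\subsection{Lifting to the Spin Group}
Let $s$ be an orthogonal involution, and let $g$ be the multiplicity of its eigenvalue $-1$. Both lifts of $s$ to the Pin group have square
\begin{equation} \label{square}
(-1)^{g(g+1)/2};
\end{equation}
see \cite[Section 3.1]{GS}. In particular the lifts of a half-turn of $\R^3$ to $\Spin(3)$ have square $-1$.

Let $Y$ be a $Q$-manifold. By a \emph{spinor bundle} on $Y$ we will mean a quaternionic line bundle with a $G$-action, which covers the action on $Y$, is quaternion-linear on fibres, and in which $z$ acts by $-1$.

\begin{lemma} \label{lift}
Let $Y$ be an acyclic $Q$-manifold, and let $\eta$ be an oriented Euclidean $Q$-vector bundle of rank $3$ on $Y$. Suppose an involution $s \in Q$ fixes a point $y$ and acts nontrivially on $\eta_y$. Then $Y$ carries a spinor bundle.
\end{lemma}

\begin{proof}
Let $E$ be the bundle of oriented orthonormal frames of $\eta$. Since $H^1(Y,\F_2)$ and $H^2(Y,\F_2)$ vanish, $\eta$ has a spin structure $\tilde E \to E$, unique up to isomorphism. By uniqueness each element of $Q$ lifts to an automorphism of the principal $\Spin(3)$-bundle $\tilde E$, and it does so in exactly two ways. These lifts form a central extension of $Q$ by $\{\pm 1\}$.

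The involution $s$ acts on $\eta_y$ by a half-turn, so by \eqref{square} its lifts have square $-1$. The extension is therefore nonsplit, and is isomorphic to $G$. Regarding $\Spin(3)$ as the unit quaternions, the required bundle is $\tilde E \times_{\Spin(3)} \mathbb H$.
\end{proof}

\section{An Action on a Disk} \label{disk}

\subsection{The Complex of Oliver and Segev}
We rely on the following result.

\begin{theorem}[{\cite[Example 3.5]{OS}}] \label{OS}
There is a $2$-dimensional $Q$-CW complex $X$, acyclic over $\Z$, whose cells are:
\begin{enumerate}
\item four orbits of vertices, with stabilizers isomorphic to $B$, $D_{p-1}$, $D_{p+1}$ and $A_4$;
\item four orbits of edges, with stabilizers isomorphic to $T$, $C_2^2$, $C_3$ and $C_2$;
\item one free orbit of $2$-cells.
\end{enumerate}
\end{theorem}

We refer to a cell by the type of its stabilizer, and we call $C_2^2$, $C_3$ and $C_2$ the \emph{small} edge groups. Only one incidence relation will be needed.

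\begin{lemma} \label{Tedge}
Each $T$-edge joins a $B$-vertex to a $D_{p-1}$-vertex.
\end{lemma}

\begin{proof}
The integer $(p-1)/4$ is odd and at least $7$, so $T$ has a subgroup $P$ whose order is an odd prime power greater than $3$. The fixed set $X^P$ is connected, and contains a $B$-vertex and a $D_{p-1}$-vertex. Comparing orders, its cells can only be vertices of these two types and $T$-edges. So some $T$-edge has ends of different types, and the $T$-edges form a single orbit.
\end{proof}

\subsection{Fixed Vectors}
For a subgroup $L \leq Q$, put
\[
f(L)=\dim V^L=\frac{1}{|L|}\sum_{x \in L}\chi(x).
\]
The values of $\chi$ give $f(U)=1$, so $f(L) \leq 1$ when $p$ divides $|L|$. Otherwise $|\chi(x)| \leq 1$ for all $x \neq 1$ in $L$. In either case
\begin{equation} \label{upper}
f(L) \leq 1+\frac{n-1}{|L|}.
\end{equation}
In particular the fixed space of each nonidentity element of $Q$ has codimension at least $(n-1)/2 \geq 7$.

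For the small edge groups we find
\[
f(C_2)=\frac{n-1}{2}, \qquad f(C_3) \geq \frac n3, \qquad f(C_2^2)=\frac{n-3}{4},
\]
and each of these is at least $3$. A subgroup $L$ properly containing one of them has order at least $4$, $6$ or $12$, respectively; for the last, recall that $8 \nmid |Q|$. Since $n \geq 15$ we have
\[
1+\frac{n-1}{4}<\frac{n-1}{2}, \qquad 1+\frac{n-1}{6}<\frac n3, \qquad 1+\frac{n-1}{12}<\frac{n-3}{4}.
\]
So by \eqref{upper} the fixed space of $L$ is strictly smaller.

The restriction $V|_T$ is the regular representation plus $\alpha$, whence $f(T)=1$. The group $T$ is maximal in both $B$ and $D_{p-1}$. The permutation character on $Q/B$ has constituents of degrees $1$ and $p$, so $f(B)=0$. In $D_{p-1}$, the values of $\chi$ on $T$ add up to $n-1$, and the other $n-1$ elements are involutions, so $f(D_{p-1})=0$.

A real vector space is not a finite union of proper subspaces. Hence:

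\begin{prop} \label{points}
Let $H$ be the stabilizer of an edge of $X$, and $K$ the stabilizer of one of its ends. There is a unit vector of $V$ whose stabilizer in $K$ is exactly $H$. If $H$ is small, there are infinitely many.
\end{prop}

{\bf Remark:} This is where $p \geq 29$ is essential. For $p=13$ one has $f(C_2^2)=f(A_4)=1$.

\subsection{Attaching Handles} \label{handles}
We first thicken the $1$-skeleton of $X$. For each orbit $Q/K$ of vertices take $Q \times_K D(V)$, where $D(V)$ is the unit disk. Each vertex is thereby replaced with a disk, on which its stabilizer acts through $V$. Orient these disks $Q$-invariantly.

Choose one edge from each orbit. If its stabilizer is $H$, choose a point with stabilizer exactly $H$ on the boundary of the disk at each of its ends. By Proposition \ref{points} and Lemma \ref{Tedge}, the eight points may be taken in distinct $Q$-orbits. Write $V|_H=\R \oplus V'$. At both points belonging to the edge, the tangent space of the boundary is $H$-isomorphic to $V'$. So we may attach the orbit of $1$-handles
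\[
Q \times_H \bigl([-1,1] \times D(V')\bigr)
\]
along small disks around these points and their translates.

The representation $V'$ has a one-dimensional summand, namely a trivial one if $H$ is small, and $\alpha$ if $H=T$. It therefore has an $H$-equivariant reflection. Composing one attaching map with this reflection if necessary, we arrange that the orientation extends over the handles.

Call the result $Y_1$. It is a compact oriented $Q$-manifold of dimension $n$, which deformation retracts equivariantly onto the $1$-skeleton of $X$. Each of its tangent representations is a restriction of $V$. All further handles will be attached in free orbits, using the following lemma.

\begin{lemma} \label{position}
Let $Y'$ be obtained from $Y_1$ by attaching finitely many free orbits of $2$-handles, and let $j \in \{1,2\}$. Every map $S^j \to Y'$ is homotopic to an embedding in $\partial Y'$ whose $Q$-translates are pairwise disjoint.
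\end{lemma}

\begin{proof}
Since $Y'$ has handles of index at most $2$, the pair $(Y',\partial Y')$ is $(n-3)$-connected, so we can push the map into $\partial Y'$. The points of $\partial Y'$ with nontrivial stabilizer form a finite union of submanifolds of codimension at least $7$. By general position the map can be made to avoid them. The quotient of their complement by $Q$ is a manifold of dimension $n-1>2j$. After a further small homotopy, the composite map to this quotient is an embedding.
\end{proof}

Apply the lemma to the attaching map of a $2$-cell of $X$. The resulting circle has trivial normal bundle, since $Y_1$ is orientable. Attach a free orbit of $2$-handles along it and its translates. This gives a manifold $Y_2$ homotopy equivalent to $X$, and so acyclic.

It remains to kill the fundamental group, which we do as in Kervaire's plus construction \cite{Ker}. Being acyclic, the oriented manifold $Y_2$ has a unique spin structure. Choose finitely many loops normally generating $\pi_1(Y_2)$. By Lemma \ref{position} and general position, we may take them and their translates to be disjoint circles in $\partial Y_2$. Frame each loop so that the spin structure extends over the corresponding $2$-handle. By uniqueness of the spin structure, the translated framings have the same property. Attaching all these handles gives a simply connected spin manifold $Y_3$. Its only reduced homology is
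\[
H_2(Y_3) \cong H_2(Y_3,Y_2),
\]
a free $\Z[Q]$-module.

By the Hurewicz theorem, Lemma \ref{position} and general position, a $\Z[Q]$-basis is represented by embedded $2$-spheres in $\partial Y_3$, all of whose translates are disjoint. Their normal bundles are trivial, because $Y_3$ is spin and $n-3 \geq 3$. Attach free orbits of $3$-handles along them, and call the result $Y$.

The manifold $Y$ is simply connected and acyclic, hence contractible. Its handles have index at most $3$, so $\partial Y$ is simply connected. The $h$-cobordism theorem \cite[Section 9]{Mil} shows that $Y$ is a disk. To summarize:

\begin{prop} \label{Y}
There are $Q$-manifolds $Y_1 \subset Y_2 \subset Y$, with $Y_1$ as above, such that:
\begin{enumerate}
\item $Y_2$ is acyclic, and is obtained from $Y_1$ by attaching a free orbit of $2$-handles.
\item $Y$ is diffeomorphic to $D^n$, and is obtained from $Y_2$ by attaching free orbits of $2$-handles and $3$-handles.
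\end{enumerate}
\end{prop}

\section{The Spinor Bundle} \label{bundle}

\subsection{A Bundle of Rank Three}
The group $Q$ has no nontrivial homomorphism to $\SO(3)$, but each vertex group has one. Represent $D_{p-1}$ and $D_{p+1}$ faithfully as dihedral rotation groups, and $A_4$ as the rotation group of a tetrahedron. By Lemma \ref{Tedge} we may take our representative $B$-vertex and $D_{p-1}$-vertex to be the ends of an edge with stabilizer $T$. Represent $B$ by the composition
\[
B \to B/U \cong T \subset D_{p-1} \to \SO(3).
\]
These choices define an oriented Euclidean $Q$-vector bundle on the vertex disks, given over $Q \times_K D(V)$ by $Q \times_K (D(V) \times \R^3)$.

To extend it over a $1$-handle with stabilizer $H$, we need the homomorphisms $H \to \SO(3)$ at the two ends to be conjugate. For $H=T$ they are equal by construction. If $H$ is small they are both injective, since each vertex representation has kernel of order $1$ or $p$. Any two injective homomorphisms from $C_2$, from $C_3$, or from $C_2^2$ into $\SO(3)$ are conjugate. So the bundle extends over $Y_1$.

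An oriented bundle on a circle is trivial. We may thus extend the bundle over one $2$-handle of $Y_2$, and then over its orbit by translation. This gives a $Q$-bundle $\eta$ on the acyclic manifold $Y_2$. At the centre of the disk of an $A_4$-vertex, each involution of $A_4$ acts on $\eta$ by a half-turn. By Lemma \ref{lift}, there is a spinor bundle on $Y_2$.

\subsection{The Action of $\SL_2(p)$}

\begin{prop} \label{xi}
The disk $Y$ carries a spinor bundle $\xi$.
\end{prop}

\begin{proof}
We extend the spinor bundle from $Y_2$, one orbit of handles at a time. The attaching region of a handle is homotopy equivalent to $S^1$ or $S^2$. As $\Spin(3)$ is connected and simply connected, the quaternionic line bundle is trivial there, and so it extends over the handle. The stabilizer of the handle in $G$ is $\langle z \rangle$, and $z$ acts on the extension by $-1$. We extend over the rest of the orbit by inducing from $\langle z \rangle$ to $G$.
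\end{proof}

Give $\xi$ an invariant metric. Forgetting the action, $\xi$ is a trivial bundle, so its unit disk bundle is $D^n \times D^4$. The group $G$ acts on it faithfully, since $Q$ is faithful on the base and $z$ acts by $-1$ on the fibres. We may also multiply by a disk with trivial action. Since $n+4=(p+9)/2$, we conclude:

\begin{theorem} \label{exists}
The group $\SL_2(p)$ acts smoothly and faithfully on $D^{d+1}$ for every $d \geq (p+7)/2$.
\end{theorem}

\subsection{Tables}
Table 1 lists the cells of $X$ and the dimensions of the fixed spaces when $p=29$. Table 2 compares the minimal dimensions of smooth and linear actions on spheres for the first few primes, following Theorem \ref{sharp}.

\begin{table}[ht]
\caption{The complex $X$ for $p=29$}
\centering
\begin{tabular}{|c|cccc|cccc|c|}
\hline
 & \multicolumn{4}{c|}{Vertices} & \multicolumn{4}{c|}{Edges} & $2$-cells \\
\hline
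Stabilizer & $B$ & $D_{28}$ & $D_{30}$ & $A_4$ & $C_{14}$ & $C_2^2$ & $C_3$ & $C_2$ & $1$ \\
Cells & 30 & 435 & 406 & 1015 & 870 & 3045 & 4060 & 6090 & 12180 \\
$f$ & 0 & 0 & 0 & 1 & 1 & 3 & 5 & 7 & 15 \\
\hline
\end{tabular}
\end{table}

\begin{table}[ht]
\caption{Least $d$ such that $\SL_2(p)$ acts faithfully on $S^d$}
\centering
\begin{tabular}{|c|ccccc|}
\hline
$p$ & 29 & 37 & 53 & 61 & 101 \\
\hline
Smooth & 18 & 22 & 30 & 34 & 54 \\
Linear & 27 & 35 & 51 & 59 & 99 \\
\hline
\end{tabular}
\end{table}

\section{The Lower Bound} \label{lower}

In this section $G$ acts faithfully on a closed manifold $M$ with the integral homology of $S^d$. Then $d \geq 1$, and the action preserves orientation since $G$ is perfect.

\subsection{Periodicity}
We recall a standard argument of Borel. Let $P \leq G$ be an $\ell$-group. Suppose it acts freely outside an invariant closed submanifold $F$, which is a mod $\ell$ homology $r$-sphere with $-1 \leq r \leq d-2$. Put $\mathcal H^j=H^j(M,F;\F_\ell)$. This is a line for $j=r+1$ and $j=d$, and is zero otherwise. The $\ell$-group $P$ acts trivially on both lines.

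The spectral sequence of the Borel construction thus has two rows. It converges to $H^*(M/P,F/P;\F_\ell)$, which vanishes in high degrees. So for large $i$ its differential is an isomorphism
\begin{equation} \label{period}
H^i(P,\mathcal H^d) \cong H^{i+d-r}(P,\mathcal H^{r+1}).
\end{equation}
It commutes with any element of $G$ which normalizes $P$ and preserves $F$.

\begin{lemma} \label{four}
If $M^z$ is nonempty, then its codimension is a positive multiple of $4$.
\end{lemma}

\begin{proof}
Since $z$ acts nontrivially and preserves orientation, the codimension is at least $2$. A Sylow $2$-subgroup $P$ acts freely outside $M^z$, as $z$ is its only involution. The dimensions of $H^i(P,\F_2)$ repeat the pattern $1,2,2,1$, so the claim follows from \eqref{period}.
\end{proof}

Now regard $U$ as a subgroup of $G$. Let $a$ generate $\F_p^\times$, and put $t=\diag(a,a^{-1})$. Conjugation by $t$ acts on $U \cong \F_p$ as multiplication by $a^2$.

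\begin{lemma} \label{fixed}
If $d<p-2$, then $U$ and $t^2$ have a common fixed point in $M$.
\end{lemma}

\begin{proof}
Let $r=\dim M^U$, so that $d-r$ is even and positive. The element $t$ acts trivially on $\mathcal H^d$, and acts on $\mathcal H^{r+1}$ by a sign $\delta$. Here $\delta=1$ if $M^U$ is empty, and otherwise $\delta$ is the degree of $t$ on $M^U$. Multiplication by a generator of $H^2(U,\F_p)$ is an isomorphism from $H^i(U,\F_p)$ to $H^{i+2}(U,\F_p)$, and $t$ scales this generator by $a^{\pm 2}$. Thus \eqref{period} gives
\[
a^{d-r}=\delta.
\]
Since $0<d-r<p-1$, we must have $\delta=-1$. In particular $M^U$ is nonempty.

The closed manifold $M^U$ is a mod $p$ homology sphere, hence a rational homology sphere. If $r$ is odd then $t$ has Lefschetz number $2$ on it, and if $r$ is even then $t^2$ does. Either way $t^2$ has a fixed point on $M^U$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

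\begin{proof}
Theorem \ref{exists} shows that (1) implies (2), and clearly (2) implies (3) and (3) implies (4). So let $M$ be as above. As $p-2 \geq (p+7)/2$, we may assume $d<p-2$. Then $G$ has no fixed point in $M$, for otherwise the $-1$-eigenspace of $z$ on the tangent space would contradict Lemma \ref{linear}.

Let $x$ be a point given by Lemma \ref{fixed}. Since $z=t^{(p-1)/2}$ is a power of $t^2$, the point $x$ lies in the mod $2$ homology sphere $F=M^z$. A perfect group acts trivially on a pair of points, so $F$ has positive dimension and is connected. The simple group $Q$ acts on $F$ nontrivially, and hence faithfully.

It follows that $U$ acts nontrivially on the tangent space of $F$ at $x$. Identify the characters of $U$ with $\F_p$. The nonzero characters occurring in the complexified tangent space are permuted by $-1$, since the representation is real, and by $a^4$, since $t^2$ fixes $x$. Now $a^4$ has odd order $(p-1)/4$, so together with $-1$ it generates a group of order $(p-1)/2$. Therefore $\dim F \geq (p-1)/2$, and Lemma \ref{four} gives
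\[
d \geq \frac{p-1}{2}+4=\frac{p+7}{2}. \qedhere
\]
\end{proof}

\section{Products} \label{products}

\subsection{Direct Products}

\begin{proof}[Proof of Theorem \ref{main}]
Write $d=18+k$, and put $\Gamma=\SL_2(29) \times C_2^k$. Let the first factor act on $D^{19}$ by Theorem \ref{exists}, and the second on $D^k$ by sign changes. Then $\Gamma$ acts faithfully on $D^{d+1}$, and so on its boundary and its interior.

Let $W$ be a faithful real representation of $\Gamma$. The centre $C_2^{k+1}$ acts on each irreducible summand of $W$ by a single character, so there are at least $k+1$ summands. On one of them $z$ acts by $-1$, and this one has dimension at least $28$ by Lemma \ref{linear}. Hence $\dim W \geq 28+k=d+10$.
\end{proof}

\subsection{External Tensor Products}
Regard the spinor bundle $\xi$ of Proposition \ref{xi} as a complex bundle of rank $2$. For $k \geq 1$, form the external tensor product
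\[
\xi^{\boxtimes k}=\xi \boxtimes \cdots \boxtimes \xi,
\]
a complex bundle of rank $2^k$ on $Y^k$. The group $G^k$ acts on it with kernel
\[
Z_k=\{(z^{e_1},\ldots,z^{e_k}) \mid e_1+\cdots+e_k \text{ is even}\}.
\]
Put $\Gamma_{p,k}=G^k/Z_k$. This is a double cover of $Q^k$, and it acts faithfully on the disk bundle of $\xi^{\boxtimes k}$.

A faithful complex representation of $\Gamma_{p,k}$ has an irreducible constituent on which the central involution acts by $-1$. This constituent is an external tensor product of $k$ irreducible representations of $G$, on each of which $z$ acts by $-1$. From Lemma \ref{linear} we obtain:

\begin{prop} \label{tensor}
The group $\Gamma_{p,k}$ acts smoothly and faithfully on a disk of dimension $k(p+1)/2+2^{k+1}$. Each of its faithful complex representations has degree at least $\left((p-1)/2\right)^k$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{superpoly}]
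Let $d$ be large, and put $\lambda=\log_2 d$. By the prime number theorem for arithmetic progressions, there is a prime $p \equiv 5 \bmod 8$ between $d/(2\lambda)$ and $d/\lambda$. Take $k=\lfloor \lambda \rfloor-2$. Then both $2^{k+1}$ and $k(p+1)/2$ are at most $d/2$. Multiplying the disk of Proposition \ref{tensor} by a disk with trivial action, we see that $\Gamma_{p,k}$ acts faithfully on $D^{d+1}$, and so on $S^d$. Its faithful representations have degree at least
\[
\left(\frac{d}{5\lambda}\right)^{\lambda-3}=d^{(1-o(1))\lambda}. \qedhere
\]
\end{proof}

{\bf Remark:} We have not decided the question of the introduction for $5 \leq d \leq 17$. Our groups also have nontrivial centre, so they leave open whether the smooth and linear minimal dimensions agree for every finite simple group, as asked in \cite{Z1}.

\end{document}
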